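\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{conjecture}[definition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\coker}{coker}

\title{Extremal asymptotics in the homology of pure surface braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth of the Betti numbers, in each fixed codimension, of the ordered configuration spaces of a punctured surface of genus at least five. In each genus at least six, we show that the total Betti number of these spaces, and of the moduli space $\M_{g,n}$, has the same order of growth in $n$ as the Euler characteristic.
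\end{abstract}

\maketitle

\section{Introduction}

The ordered configuration spaces of a surface classify its pure braid groups, and they are the fibers from which the moduli spaces of pointed curves are assembled. In genus zero, their cohomology has been known since Arnold \cite{Arnold}. In positive genus, a good deal is known in a fixed degree, where the Betti numbers grow polynomially \cite{Church,CEF,Pagaria}, and in the unordered setting, where they have been calculated completely.\footnote{See \cite{DCK}, and \cite{HuangRamos} for a Hodge theoretic refinement.} Neither line of work sees the bulk of the cohomology of the ordered spaces, which is factorially large. To our knowledge, its size has not been determined even up to a power of the number of particles. We determine its order of growth, and locate the degrees in which it lies, in every genus $g\geq6$.

Write $\Sigma_{g,p}$ for the closed oriented surface of genus $g$ with $p$ points removed, and $F_n(X)$ for the space of $n$ distinct ordered points in $X$. For $p\geq1$, the cohomology of $F_n(\Sigma_{g,p})$ vanishes above degree $n$, so we regard $H^{n-j}$ as the cohomology in \emph{codimension} $j$. Setting $r=2g+p-2$, the Euler characteristic of this space is $(-1)^n\chi_p(n)$, where
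\[\chi_p(n)=r(r+1)\cdots(r+n-1)\sim\frac{n^{r-1}\,n!}{(r-1)!}.\]

\begin{theorem}\label{thm:codim}
For $g\geq5$ and $j\geq0$, there is a constant $0<c_j(g)<\infty$ such that, for every $p\geq1$, we have
\[\dim H^{n-j}(F_n(\Sigma_{g,p});\Q)\sim \frac{c_j(g)}{(2g+p-3)!}\,n^{2g+p-3}\,n!\]
as $n\to\infty$.
\end{theorem}

In slightly higher genus, these groups account asymptotically for all of the cohomology. The constants themselves can be identified in the limit of large genus.

\begin{theorem}\label{thm:total}
For $g\geq6$, the sum $c(g)=\sum_jc_j(g)$ is finite and at least $e^2$, and, for every $p\geq1$, we have
\[\dim H^*(F_n(\Sigma_{g,p});\Q)\sim \frac{c(g)}{(2g+p-3)!}\,n^{2g+p-3}\,n!.\]
Moreover, $c_j(g)\to e/j!$ and $c(g)\to e^2$ as $g\to\infty$.
\end{theorem}

Our estimates pass to the moduli space $\M_{g,n}$ of smooth $n$-pointed curves, whose middle degree is $n+3g-3$.

\begin{theorem}\label{thm:moduli}
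For $g\geq6$, there is a constant $C=C(g)$ such that, for all $n>2g+2$ and $j\geq0$, we have
\begin{align*}
|\chi(\M_{g,n})|\leq\dim H^*(\M_{g,n};\Q)&\leq C\,|\chi(\M_{g,n})|,\\
\sum_{i\leq n+3g-3-j}\dim H^i(\M_{g,n};\Q)&\leq C\,(4/5)^j\,|\chi(\M_{g,n})|.
\end{align*}
In particular, the total Betti number of $\M_{g,n}$ has exact order $n^{2g-3}n!$. The same conclusions hold for $F_n(\Sigma_{g,0})$, with $n$ in place of $n+3g-3$.
\end{theorem}

\begin{remark}
The cohomology of $\M_{g,n}$ vanishes above degree $n+4g-4$ \cite{Harer}. Thus, all but an arbitrarily small proportion of it lies within a distance of the middle degree that is independent of $n$.
\end{remark}

\subsection{Euler characteristics}
Harer and Zagier \cite{HarerZagier} calculated the orbifold Euler characteristic of $\M_{g,n}$. For $n>2g+2$, where pointed curves have no automorphisms, their formula gives
\begin{equation}\label{eq:HZ}
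|\chi(\M_{g,n})|=\frac{|B_{2g}|}{2g}\cdot\frac{(2g+n-3)!}{(2g-2)!}.
\end{equation}
This is the classical lower bound for the total Betti number, and it is natural to ask how much cohomology it misses. The best upper bound of which we are aware comes from the Fadell--Neuwirth fibrations \cite{FadellNeuwirth}, or from counting generators in the spectral sequence of Cohen--Taylor and Totaro \cite{CohenTaylor,Totaro}. For each of the spaces above, it exceeds the Euler characteristic by a factor of order $n^2$. In codimension $j$, the corresponding factor is of order $n(\log n)^j$. Our theorems remove these factors.

For the compactification $\overline{\M}_{g,n}$, Choi and Kiem \cite{ChoiKiem} recently found the asymptotics of the Betti numbers in fixed genus. Their method rests on purity, which allows Betti numbers to be read from Hodge--Deligne polynomials. The spaces considered here are not pure, and the problem is to control the ranks of differentials.

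\subsection{Low genus}
Some hypothesis on the genus is necessary. For $g=0$ and $p\geq3$, the Poincar\'e polynomial of $F_n(\Sigma_{0,p})$ is $\prod_{m=1}^{n}(1+(r+m)t)$, so the upper bounds just mentioned are attained. For $g=p=1$, the virtual Poincar\'e polynomial is $\prod_{m=0}^{n-1}(t^2-2t-m)$. Evaluating at $t=e^{i\pi/3}$ shows that the total Betti number is at least $\prod_{m=0}^{n-1}(m+\frac32)$, which has order $n^{1/2}\chi_1(n)$.

Our method does not decide the remaining cases. We leave Theorem \ref{thm:codim} open for $2\leq g\leq4$, and Theorems \ref{thm:total} and \ref{thm:moduli} open for $2\leq g\leq5$.

\subsection{Extremal stability}
Knudsen, Miller, and Tosteson \cite{KMT} showed that the Betti numbers in fixed codimension of the \emph{unordered} configuration spaces of an even dimensional manifold are eventually quasi-polynomial, a phenomenon they call extremal stability. Theorem \ref{thm:codim} is an asymptotic counterpart for ordered configurations on surfaces. For moduli spaces, we obtain only the order of growth, but we expect the same constants to appear.

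\begin{conjecture}
For $g\geq6$ and $j\geq0$, the ratio of $\dim H^{n+3g-3-j}(\M_{g,n};\Q)$ to $|\chi(\M_{g,n})|$ tends to $c_j(g)$.
\end{conjecture}

\subsection{Outline of argument}
Our asymptotic viewpoint comes from, and our argument has a parallel in, the work of Hainaut, Knudsen, and Wawrykow on graphs \cite{HKW}. They explode a graph at bivalent vertices and recover the homology of its ordered configuration spaces from Tor groups, computed by a tensor product of two-term Koszul complexes, one for each exploded vertex. Treating these factors one at a time, they show that the higher Tor groups are negligible on a scale of the form $n^{a}n!$.

We show that the cohomology of $F_n(\Sigma_{g,p})$ is likewise bounded by the homology of an iterated two-term complex, now with one factor for each \emph{particle}. The differential in the factor belonging to a given particle is built from operators acting on the later particles. We again treat the factors one at a time. Their number now grows with $n$, however, so a small loss at each step would change the exponent, and the losses must be kept summable.

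A factor causes no loss once it has been replaced by a free module. Each later particle can be used to modify the exponents in its differential by a step of a random walk, and the factor becomes free when the walk reaches zero. The factors compete for the later particles, so those not yet free form a queue. We bound the ratio of the total Betti number to the Euler characteristic by an exponential moment of the length of this queue. For $g\geq6$, this moment stays bounded.

Section \ref{section:algebra} treats two-term complexes, Section \ref{section:surfaces} gives the topological input, and Section \ref{section:asymptotics} contains the necessary facts about sequences and queues. In Section \ref{section:main}, we deduce the main results from a single estimate, whose proof occupies Section \ref{section:estimate}.

\subsection{Conventions}
All vector spaces and all (co)homology groups are rational. From now on, $g\geq2$ and $p\geq1$, and we suppress $g$ from the notation when it is fixed. We write
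\[\beta_{p,j}(n)=\dim H^{n-j}(F_n(\Sigma_{g,p})),\qquad \beta_p(n;u)=\sum_{j\geq0}\beta_{p,j}(n)u^j,\]
so that $\beta_p(n;-1)=\chi_p(n)$. Complexes are graded homologically. Given $u>0$ and a finite dimensional complex $D$, we write $P(D)=\sum_ju^j\dim H_j(D)$. The letter $\zeta$ denotes the Riemann zeta function.

\section{Two-term complexes}\label{section:algebra}

This section introduces the complexes from which our model is built, together with the one nontrivial algebraic fact we need about them, Lemma \ref{lem:split}. Throughout, $R$ is a polynomial ring over $\Q$.

\subsection{Basic estimates}
We will twice use the following standard device. Suppose that a finite dimensional complex $D$ is a direct sum of graded subspaces indexed by integer \emph{weights}, and that no component of its differential lowers the weight. Let $\mathrm{gr}\,D$ be the complex obtained by keeping only the components that preserve weight. The spectral sequence of the weight filtration gives $\dim H_j(D)\leq\dim H_j(\mathrm{gr}\,D)$ for every $j$.

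\begin{definition}
Given distinct variables $x_1,\ldots,x_\ell$ of $R$ and $\bk\in\Z_{\geq0}^\ell$, we write $K(\bk)$ for the complex
\[R\longrightarrow R^\ell,\qquad 1\mapsto (x_1^{k_1},\ldots,x_\ell^{k_\ell}),\]
placed in degrees $1$ and $0$.
\end{definition}

This complex is a free resolution of its cokernel, so tensoring with it computes Tor.

\begin{lemma}\label{lem:bounds}
For a finite dimensional complex $D$ of $R$-modules, we have
\[(\ell-1)P(D)\leq P(K(\bk)\otimes_RD)\leq(\ell+u)P(D).\]
If some $k_i$ vanishes, then the first inequality is an equality.
\end{lemma}
\begin{proof}
Writing $\varphi_j:H_j(D)\to H_j(D)^\ell$ for the map induced by the differential of $K(\bk)$, we have the exact sequence
\[0\to\coker\varphi_j\to H_j(K(\bk)\otimes_RD)\to\ker\varphi_{j-1}\to0,\]
which implies both inequalities. If some $k_i$ vanishes, then every $\varphi_j$ is injective.
\end{proof}

\subsection{Changing an exponent}
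Let $V$ be a two dimensional vector space with an endomorphism $\eta\neq0$ such that $\eta^2=0$. Substituting $x_i+\eta$ for $x_i$ in the differential of $K(\bk)$ produces a complex $V\otimes R\to(V\otimes R)^\ell$. The following is a form of the Clebsch--Gordan rule, in which $\delta_i$ denotes the $i$th standard basis vector.

\begin{lemma}\label{lem:split}
If $k_i\geq1$, then this complex is isomorphic to $K(\bk+\delta_i)\oplus K(\bk-\delta_i)$.
\end{lemma}
\begin{proof}
Write $x=x_i$ and $k=k_i$. In a suitable basis, the $i$th component of the differential is
\[(x+\eta)^k=\begin{pmatrix}x^k&0\\kx^{k-1}&x^k\end{pmatrix}.\]
Since $k$ is invertible in $\Q$, the Smith normal form of this matrix over $\Q[x]$ is $\mathrm{diag}(x^{k-1},x^{k+1})$. Make the corresponding changes of basis in the source and in the $i$th summand of the target. In the other summands of the target, make the same change of basis as in the source. The other components of the differential are scalar matrices, so they are unaffected.
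\end{proof}

\section{Configuration spaces of surfaces}\label{section:surfaces}

We need two kinds of topological information. The first is a list of relations among the numbers $\beta_{p,j}(n)$, which will turn upper bounds into asymptotic formulas. The second is a chain model, from which the upper bounds will come.

\subsection{Adding particles and punctures}
All of the following relations are known or standard. For the first, together with its history and refinements, see \cite{Huang}.

\begin{proposition}\label{prop:relations}
With $r=2g+p-2$, we have the following.
\begin{enumerate}
\item $\beta_{p+1,j}(n)=\beta_{p,j}(n)+n\,\beta_{p+1,j}(n-1)$.
\item $r\,\beta_{p+1,j}(n)\leq\beta_{p,j}(n+1)\leq(r+1)\,\beta_{p+1,j}(n)+\beta_{p+1,j-1}(n)$.
\item $\beta_{p,j}(n+1)\leq(r+n+1)\,\beta_{p,j}(n)+\beta_{p,j-1}(n)$.
\item $\sum_{k=0}^j(-1)^k\binom nk\beta_{p,j-k}(n-k)\geq0$ for $n\geq j$.
\end{enumerate}
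\end{proposition}
\begin{proof}
Write $X=\Sigma_{g,p}$, and let $X'$ be the complement of a point of $X$.

For (1), the complement of $F_n(X')$ in $F_n(X)$ is a closed submanifold of codimension $2$ with trivial normal bundle, consisting of $n$ copies of $F_{n-1}(X')$. Since $X$ has a puncture, its identity is isotopic through embeddings to an embedding with image in $X'$. Therefore, $F_n(X')\to F_n(X)$ is surjective on homology, and the Gysin sequence breaks into short exact sequences
\[0\to H_{i-1}(F_{n-1}(X'))^{\oplus n}\to H_i(F_n(X'))\to H_i(F_n(X))\to0.\]

For (2), use the bundle $F_{n+1}(X)\to X$ with fiber $F_n(X')$. The base is equivalent to a wedge of $r+1$ circles, so the Serre spectral sequence collapses. For any local system $V$, we have $\dim H^0(X;V)\leq\dim V$ and $r\dim V\leq\dim H^1(X;V)\leq(r+1)\dim V$, and the claim follows.

For (3), use the bundle $F_{n+1}(X)\to F_n(X)$. The fiber is equivalent to a wedge of $r+n+1$ circles. Its first homology is an extension of trivial local systems, namely of $H_1(X)$ by the span of small loops around the $n$ particles. The Serre spectral sequence now gives the claim.

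For (4), the groups $H^i(F_n(X))$ form an $\mathrm{FI}\sharp$-module, since $X$ is the interior of a compact surface with nonempty boundary \cite[\S6.4]{CEF}. By the classification of such modules \cite[Thm.~4.1.5]{CEF}, we have $\dim H^i(F_n(X))=\sum_m\binom nmw_i(m)$ for integers $w_i(m)\geq0$. By binomial inversion, the sum in question is $w_{n-j}(n)$.
\end{proof}

\begin{remark}
In the notation of \cite{HKW}, the number $\chi_p(n)$ is the dimension of the twisted algebra $\mathcal{A}_r$ in weight $n$. Relation (1) says that a puncture has the same effect on dimensions as an interval component of a graph. Theorem \ref{thm:total} says that, in large genus, the total cohomology has nearly the size of $\mathcal{S}_2\otimes\mathcal{A}_r$.
\end{remark}

\subsection{A Koszul model}
Fix $L\geq0$ and $n\geq0$, and set $N=L+n$. We will model $n$ particles in $\Sigma_{g,L+1}$, numbering them from $L+1$ to $N$. Let $\B$ be a symplectic basis of $H^1(\Sigma_{g,0})$, whose $2g$ elements we call \emph{colors}. Write $h\mapsto h^\vee$ for the involution of $\B$ exchanging the two members of each symplectic pair.

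\begin{construction}\label{construction:model}
For $L<t\leq N$, let $Y_t$ be the graded vector space with basis
\[1_t\ \text{ in degree }1,\qquad h_t\ \ (h\in\B)\quad\text{and}\quad G_{s,t}\ \ (1\leq s<t)\ \text{ in degree }0.\]
Define endomorphisms $\partial_h$ and $\eta_{s,h}$ of $Y_t$ by
\[\partial_h(1_t)=h^\vee_t,\qquad\eta_{s,h}(G_{s,t})=h_t,\]
with all other basis vectors sent to zero. The composite of any two of these endomorphisms vanishes.

For $L\leq t\leq N$, set $D_t=Y_{t+1}\otimes\cdots\otimes Y_N$, so that $D_N=\Q$. Let $x_{s,h}$ be the operator on $D_t$ given by the sum of the operators $\eta_{s,h}$ on all factors $Y_{t'}$ with $t'>s$. Let $\partial_h^{(s)}$ denote $\partial_h$ acting on the factor $Y_s$, with the Koszul sign. Given signs $\varepsilon_{s,h}$, define
\[d=\sum_{s=t+1}^N\sum_{h\in\B}\varepsilon_{s,h}\,\partial_h^{(s)}x_{s,h}.\]
The operators $x_{s,h}$ commute with each other and with the $\partial_{h'}^{(s')}$, and the latter anticommute and square to zero. Thus, $D_t$ is a complex of modules over the polynomial ring
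\[R_t=\Q[x_{s,h}:1\leq s\leq t,\ h\in\B].\]
\end{construction}

\begin{proposition}\label{prop:model}
For a suitable choice of signs, $\beta_{L+1,j}(n)\leq\dim H_j(D_L)$ for all $j$.
\end{proposition}
\begin{proof}
Write $X=\Sigma_{g,L+1}$. By \cite{CohenTaylor} and \cite[Thm.~1]{Totaro}, there is a multiplicative spectral sequence converging to $H^*(F_n(X))$ with the following description. Its $E_2$-page is the graded commutative $H^*(X^n)$-algebra generated by classes $G_{s,t}=G_{t,s}$ of degree $1$, for distinct $L<s,t\leq N$. These are subject to the Arnold relations and to the relations $a_sG_{s,t}=a_tG_{s,t}$ for $a\in H^*(X)$, where $a_s$ is the pullback of $a$ from the factor numbered $s$. The differential $d_2$ vanishes on $H^*(X^n)$ and sends $G_{s,t}$ to the pullback of the diagonal class. The diagonal class of $X$ is restricted from the closed surface, and $H^2(X)=0$, so
\[d_2G_{s,t}=\sum_{h\in\B}\pm h^\vee_sh_t\qquad(s<t),\]
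with signs depending only on $h$. It suffices to bound the homology of $d_2$.

Extend $\B$ to a basis of $H^1(X)$ by $L$ further classes. For $s\leq L$, write $G_{s,t}$ for the pullback of the $s$th of these from the factor numbered $t$. Additively, $E_2$ is a sum over the set partitions of the particles. The summand of a partition is the tensor product, over its blocks, of $H^*(X)$ with the top degree part of the Arnold algebra of the block. Use Arnold's monomial basis \cite{Arnold}, and place the class from $H^*(X)$ on the least element of each block. We find that $E_2$ has a basis consisting of the products $y_{L+1}\cdots y_N$, where each $y_t$ is $1$, some $h_t$, or some $G_{s,t}$ with $1\leq s<t$. This identifies $E_2$ with $D_L$ as a vector space, and it identifies cohomological degree $n-j$ with degree $j$.

When $y_t=G_{v,t}$ with $v>L$, call $v$ the \emph{parent} of $t$. A basis element thus determines a forest, in which parents are smaller than their children. The differential is a sum over such $t$ of the results of replacing $y_t$ by $\sum_h\pm h_v^\vee h_t$. The relations allow us to replace $h_v^\vee$ by $h_s^\vee$, where $s\leq v$ is the root of the tree containing $v$. Since $H^2(X)=0$, the result vanishes unless $y_s=1$. In that case, we move $h^\vee_s$ to position $s$, and the term in question becomes the substitution
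\begin{equation}\label{eq:term}
(y_s,y_t)=(1,G_{v,t})\longmapsto(h^\vee_s,h_t).
\end{equation}
The sign from this move and the sign from the Leibniz rule combine to give $(-1)^{|y_{L+1}|+\cdots+|y_{s-1}|}$, in terms of cohomological degrees. This is the Koszul sign of $\partial_h^{(s)}$ multiplied by $(-1)^{s-L-1}$.

Assign to a basis element the weight
\[\sum_{s:\,y_s=1}s\;-\sum_{t:\,y_t=G_{v,t}}v.\]
The substitution \eqref{eq:term} raises the weight by $v-s\geq0$. The terms that preserve weight are those with $v=s$, and their sum is the differential of $D_L$.
\end{proof}

\section{Asymptotics of sequences and queues}\label{section:asymptotics}

The material in this section is elementary and involves no topology. After a convergence criterion, we describe the queue that will record the progress of our induction, and we find its invariant measure.

\subsection{A convergence criterion}

\begin{lemma}\label{lem:tauber}
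Let $a(n)$ and $b(n)$ be bounded sequences, and let $r,C>0$. Suppose that, for $n\geq1$, we have
\[b(n)-b(n-1)=\frac{r}{r+n}\big(a(n)-b(n-1)\big)\geq0,\qquad a(n+1)\leq a(n)+\frac Cn.\]
Then the two sequences converge to the same limit.
\end{lemma}
\begin{proof}
The sequence $b$ is nondecreasing, hence convergent. Therefore, the non-negative sequence $E(n)=a(n)-b(n-1)$ satisfies $\sum_nE(n)/n<\infty$. We also have $E(n+1)\leq E(n)+C/n$. Given $\epsilon>0$, it follows that there is $\delta>0$ such that, if $E(n)\geq\epsilon$, then $E(m)\geq\epsilon/2$ for $(1-\delta)n\leq m\leq n$. These terms contribute at least $\epsilon\delta/2$ to the convergent series, so $E(n)\geq\epsilon$ for only finitely many $n$.
\end{proof}

\subsection{Types}
Fix $\ell\geq3$. A \emph{type} is a pair $\tau=(T,\bk)$, where $T$ is an ordered $\ell$-tuple of distinct colors and $\bk\in\Z_{>0}^\ell$. If $i$ is the first index at which $\bk$ attains its minimum, then we call the $i$th entry of $T$ the \emph{active color} of $\tau$, and we set
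\[\tau^\pm=(T,\bk\pm\delta_i).\]
If $k_i=1$, then $\tau^-$ is not a type, and we say that it is \emph{finished}. The \emph{walk} moves from $\tau$ to $\tau^+$ or to $\tau^-$, each with probability $\frac12$, and it stops when it is finished.\footnote{For the general problem of choosing which of several random walks to advance, see \cite{DTW}.} We write $\mathbf1=(1,\ldots,1)$.

\begin{lemma}\label{lem:walk}
The expected number of steps of the walk starting at $(T,\mathbf1)$ is $2\zeta(\ell-1)$.
\end{lemma}
\begin{proof}
Divide the walk into stages $(m,i)$, for $m\geq1$ and $0\leq i<\ell$. The stage $(m,i)$ begins when the first $i$ exponents equal $m+1$ and the rest equal $m$. During this stage, the exponent $k_{i+1}$ performs a simple random walk until it reaches $0$ or $m+1$. By the gambler's ruin formulas, this takes $m$ steps on average and ends at $m+1$ with probability $\frac m{m+1}$. Thus, the stage $(m,i)$ is reached with probability $m^{-\ell}(\frac m{m+1})^i$, and the expected number of steps is
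\[\sum_{m\geq1}m^{1-\ell}\sum_{i=0}^{\ell-1}\Big(\frac m{m+1}\Big)^i=\sum_{m\geq1}m(m+1)\big(m^{-\ell}-(m+1)^{-\ell}\big)=2\sum_{m\geq1}m^{1-\ell},\]
where the last step is summation by parts.
\end{proof}

\subsection{Schedules}
The next definition isolates the condition under which one particle can advance several walks at once.

\begin{definition}\label{def:compatible}
The types $\tau_1,\ldots,\tau_a$ are \emph{compatible} with the $\ell$-tuple $T$ if $\B$ has a linear order with the following properties.
\begin{enumerate}
\item The first $\ell$ colors are the colors $h^\vee$ with $h\in T$.
\item The active colors of the $\tau_i$ are distinct and are not among the first $\ell$.
\item The active color of each $\tau_i$ precedes the other colors of $\tau_i$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:schedule}
A \emph{schedule} consists of a set $\T$ of $\ell$-tuples of distinct colors, a partition of the types with tuple in $\T$ into $M$ nonempty classes called \emph{stations}, and a random pair $(T,A)$, where $T\in\T$ and $A$ is a set of stations. We require the following.
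\begin{enumerate}
\item Any family containing at most one type from each station in $A$, and no other types, is compatible with $T$.
\item Every station lies in $A$ with the same probability $\alpha>0$.
\item The walk starting at the random type $(T,\mathbf1)$ takes the same expected number of steps from each station.
\end{enumerate}
The \emph{capacity} of the schedule is $\kappa=\alpha M$, the expected size of $A$.
\end{definition}

By compatibility, we always have $|A|\leq2g-\ell$. We will use two schedules, one for small genus and one for large.

\begin{example}\label{example:small}
Let $g\geq3$ and $\ell=3$, and let $\T$ be the set of all triples of distinct colors. Two types lie in the same station if they have the same active color $h$ and the same set $\{h',h''\}$ of other colors. Choose an ordering $h^1,\ldots,h^{2g}$ of $\B$ uniformly at random. Let $T=((h^1)^\vee,(h^2)^\vee,(h^3)^\vee)$, and let $A$ consist of the stations $(h^i,\{h^{i+1},h^{i+2}\})$ for $4\leq i\leq2g-2$. The chosen ordering witnesses compatibility. The laws of $T$ and of $A$ are each invariant under all permutations of $\B$, and these act transitively on stations, so the other two conditions hold. The capacity is $2g-5$.
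\end{example}

\begin{example}\label{example:large}
Let $g\geq\ell\geq3$ and $M=\lfloor g/\ell\rfloor$. Choose one color from each symplectic pair, and let $\T$ consist of $M$ disjoint $\ell$-tuples of the chosen colors. Two types lie in the same station if they have the same tuple. Let $T$ be uniform in $\T$, and let $A$ be the set of all stations. For compatibility, list first the duals of the colors of $T$, then the active colors, and then the rest. The capacity is $M$.
\end{example}

\subsection{The invariant measure}
Fix a schedule, and let $\nu$ be the law of the random type $(T,\mathbf1)$. A \emph{queue} is a finite multiset $q$ of types with tuple in $\T$. We write $|q|$ for its size, $q_\tau$ for the multiplicity of $\tau$, and $q_\sigma$ for the number of its elements in the station $\sigma$. Let $\G$ be the rate matrix, with row sums zero, of the following transitions.
\begin{itemize}
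\item An element of type $\tau$ is added at rate $(\ell-1)\nu(\tau)$.
\item Each element $\tau$ of $q$, lying in the station $\sigma$, is replaced by $\tau^+$ at rate $\alpha/q_\sigma$ and by $\tau^-$ at the same rate. A finished element is deleted.
\end{itemize}
The total rate of leaving any queue is at most $\ell-1+2\kappa\leq4g$.

This process is a network of processor sharing queues, and the next result is a case of the classical product formula for such networks \cite{BCMP,Kelly}. We include the short proof.

\begin{lemma}\label{lem:invariant}
Set $\rho=(\ell-1)\zeta(\ell-1)/\kappa$. There is a non-negative function $\pi$ on queues such that $\pi(\varnothing)=1$, $\pi\G=0$, and
\[\sum_q\pi(q)z^{|q|}=(1-z\rho)^{-M}\qquad(0\leq z<1/\rho).\]
\end{lemma}
\begin{proof}
Let $\gamma(\tau)$ be the expected number of visits to $\tau$ of the walk with initial law $\nu$. Write $\theta(\tau',\tau)$ for the transition probabilities of the walk and $\theta(\tau,\dagger)$ for the probability of finishing in one step from $\tau$. By Lemma \ref{lem:walk}, the walk finishes almost surely, so
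\begin{equation}\label{eq:green}
\gamma(\tau)=\nu(\tau)+\sum_{\tau'}\gamma(\tau')\theta(\tau',\tau),\qquad\sum_\tau\gamma(\tau)\theta(\tau,\dagger)=1.
\end{equation}
Define
\[\rho_\tau=\frac{(\ell-1)\gamma(\tau)}{2\alpha},\qquad\pi(q)=\prod_\sigma q_\sigma!\,\prod_\tau\frac{\rho_\tau^{\,q_\tau}}{q_\tau!}.\]
By Lemma \ref{lem:walk} and condition (3) of Definition \ref{def:schedule}, the sum of the $\rho_\tau$ over any station is $\rho$. The generating function follows from the multinomial theorem.

For invariance, define the flow along a transition to be its rate times the value of $\pi$ at its source. If $\tau$ lies in $\sigma$, then the total flow out of $q+\tau$ through steps of elements of type $\tau$ is
\[\pi(q+\tau)\cdot2\alpha\,\frac{q_\tau+1}{q_\sigma+1}=2\alpha\rho_\tau\pi(q)=(\ell-1)\gamma(\tau)\pi(q).\]
By the first equation of \eqref{eq:green}, this equals the flow into $q+\tau$ through transitions creating an element of type $\tau$, whether by addition or by a step. By the second, the flow into $q$ through deletions is $(\ell-1)\pi(q)$, which is the flow out of $q$ through additions. These identities account for every transition into or out of a given queue.
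\end{proof}

\section{Deduction of the main results}\label{section:main}

We now state the estimate on which everything depends, and we derive the theorems of the introduction from it. The proof of the estimate is left to Section \ref{section:estimate}.

\subsection{Main reduction}

\begin{theorem}\label{thm:estimate}
Fix a schedule of $\ell$-tuples with $M$ stations and capacity $\kappa$, and let $u>0$ satisfy $(\ell+u)\zeta(\ell-1)<\kappa$. Set
\[\rho=\frac{(\ell-1)\zeta(\ell-1)}{\kappa},\qquad z=\frac{\ell+u}{\ell-1},\qquad Z_L=\sum_{|q|\leq L}\pi(q).\]
Then, for all $L\geq4g$ and $n\geq0$, we have
\[\frac{\beta_{L+1}(n;u)}{\chi_{L+1}(n)}\leq\frac{(1-z\rho)^{-M}}{Z_L}.\]
\end{theorem}

The hypothesis on $u$ says exactly that $z\rho<1$. Since $z>1$, it implies that $Z_L$ tends to $(1-\rho)^{-M}$ as $L\to\infty$.

Proposition \ref{prop:relations}(2) gives $\beta_p(n+1;u)\leq(r+1+u)\beta_{p+1}(n;u)$, while $\chi_p(n+1)=r\chi_{p+1}(n)$. Hence, boundedness in $n$ of $\beta_p(n;u)/\chi_p(n)$ descends from large $p$ to all $p$. Applying the theorem to Example \ref{example:small}, we conclude that, for every $p\geq1$,
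\begin{equation}\label{eq:bounded}
\sup_n\frac{\beta_p(n;u)}{\chi_p(n)}<\infty\qquad\text{whenever}\quad u>0\ \text{ and }\ (3+u)\zeta(2)<2g-5.
\end{equation}
Since $3\zeta(2)<4.94$, some $u>0$ is allowed for $g\geq5$. Since $\frac{17}4\zeta(2)<6.992$, the value $u=\frac54$ is allowed for $g\geq6$.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
By \eqref{eq:bounded}, the sequence $\beta_{p,j}(n)/\chi_p(n)$ is bounded for all $p$ and $j$. Fix $p$ and $j$, and set
\[a(n)=\frac{\beta_{p,j}(n)}{\chi_p(n)},\qquad b(n)=\frac{\beta_{p+1,j}(n)}{\chi_{p+1}(n)}.\]
Part (1) of Proposition \ref{prop:relations} gives $b(n)=\frac r{r+n}a(n)+\frac n{r+n}b(n-1)$, and part (2) gives $a(n)\geq b(n-1)$. Since $\chi_p(n+1)=(r+n)\chi_p(n)$, part (3) and boundedness give $a(n+1)\leq a(n)+C/n$ for some $C$.

By Lemma \ref{lem:tauber}, the sequences $a$ and $b$ have a common finite limit $c_j(g)$, which is therefore independent of $p$. The sequence $b$ is nondecreasing, and $b(j)>0$ because $\beta_{p+1,j}(j)=\dim H^0(F_j(\Sigma_{g,p+1}))=1$. Thus, $c_j(g)>0$.
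\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:total}]
Set $C_g(v)=\sum_jc_j(g)v^j$. By \eqref{eq:bounded} with $u=\frac54$, the ratio $\beta_{p,j}(n)/\chi_p(n)$ is at most a constant times $(4/5)^j$, uniformly in $n$. By dominated convergence, $\beta_p(n;v)/\chi_p(n)$ tends to $C_g(v)$ for $|v|<\frac54$. Taking $v=1$ gives the asymptotic formula, and taking $v=-1$ gives $C_g(-1)=1$.

Divide the inequality of Proposition \ref{prop:relations}(4) by $\chi_p(n)$ and let $n\to\infty$. Since $\binom nk\chi_p(n-k)/\chi_p(n)$ tends to $1/k!$, the coefficients $\tilde c_j(g)$ of the series
\[\widetilde C_g(v)=e^{-v}C_g(v)\]
are non-negative. Hence, $\widetilde C_g(1)\geq\widetilde C_g(-1)=e$, which is the inequality $c(g)\geq e^2$.

For the last claim, fix $\ell\geq3$. When $g$ is large, Theorem \ref{thm:estimate} applies to Example \ref{example:large} with $u=2$. Letting first $n$ and then $L$ tend to infinity, Fatou's lemma gives
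\[C_g(2)\leq\Big(\frac{1-\rho}{1-z\rho}\Big)^M.\]
Here $M\rho=(\ell-1)\zeta(\ell-1)$ and $z-1=3/(\ell-1)$, so the right side tends to $e^{3\zeta(\ell-1)}$ as $g\to\infty$. Since $\ell$ was arbitrary, we have $\limsup_g\widetilde C_g(2)\leq e$. But $e\leq\widetilde C_g(1)\leq\widetilde C_g(2)$, so both of these quantities tend to $e$, and
\[\sum_{j\geq1}\tilde c_j(g)\leq\widetilde C_g(2)-\widetilde C_g(1)\longrightarrow0.\]
It follows that $\tilde c_0(g)\to e$. Therefore, $c_j(g)=\sum_{k\leq j}\tilde c_{j-k}(g)/k!$ tends to $e/j!$, and $c(g)=e\,\widetilde C_g(1)$ tends to $e^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
Let $X_n$ denote either $\M_{g,n}$ or $F_n(\Sigma_{g,0})$. Its rational cohomology is that of a group $\Gamma_n$, the pure mapping class group or the pure braid group, respectively. In both cases, forgetting all but the first point gives an extension \cite{Birman,FadellNeuwirth}
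\[1\to\pi_1F_{n-1}(\Sigma_{g,1})\to\Gamma_n\to\Gamma_1\to1,\]
and $F_{n-1}(\Sigma_{g,1})$ is aspherical.

The group $\Gamma_1$ has a subgroup of finite index with a finite classifying space, say with $m$ cells; for the mapping class group, see \cite{Harer}. By transfer, we have $\dim H^*(\Gamma_1;V)\leq m\dim V$ for every finite dimensional rational representation $V$. The Hochschild--Serre spectral sequence now gives
\[\sum_iu^{n-1-i}\dim H^i(X_n)\leq m\,\beta_1(n-1;u)\qquad(u\geq1).\]
For $u=1$ and for $u=\frac54$, the right side is at most a constant times $\chi_1(n-1)$, by \eqref{eq:bounded}. Finally, $\chi_1(n-1)=(2g+n-3)!/(2g-2)!$ is a positive multiple of $|\chi(X_n)|$, with a factor independent of $n$. This holds by \eqref{eq:HZ} in the first case and by multiplicativity in the second. Both upper bounds follow, and the lower bound is immediate.
\end{proof}

\section{The main estimate}\label{section:estimate}

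It remains to prove Theorem \ref{thm:estimate}. We fix the data of its statement and use the complexes $D_t$ of Construction \ref{construction:model}. By Proposition \ref{prop:model}, it suffices to bound $P(D_L)$. We do so by removing the factors $Y_t$ one at a time, keeping a record of the two-term complexes that they leave behind.

\subsection{Auxiliary complexes}

\begin{definition}
For $L\leq t\leq N$, a \emph{roster} $\omega$ at time $t$ is a subset $I\subseteq\{1,\ldots,t\}$, together with a type $\tau_s$ with tuple in $\T$ for each $s\in I$. If $\tau_s=(T,\bk)$, then we write $K_s(\tau_s)$ for the complex $K(\bk)$ over $R_t$ in the variables $x_{s,h}$ with $h\in T$. We set
\[K_\omega=\bigotimes_{s\in I}K_s(\tau_s),\qquad f_t(\omega)=\frac{P(K_\omega\otimes_{R_t}D_t)}{(\ell-1)^{|I|}},\]
where the tensor product defining $K_\omega$ is taken over $R_t$.
\end{definition}

If one of the types in a roster is replaced by a finished one, then we delete its index from $I$. By the last statement of Lemma \ref{lem:bounds}, the formula for $f_t$ gives the same value before and after this deletion. Repeated use of the inequalities of the same lemma gives
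\begin{equation}\label{eq:ends}
P(D_t)\leq f_t(\omega)\leq z^{|I|}P(D_t).
\end{equation}

\subsection{Removing a particle}
A roster at time $t-1$ is also a roster at time $t$. We write $\omega+T$ for the result of adjoining to it the index $t$, with type $(T,\mathbf1)$. For $s\in I$, we write $\omega_s^\pm$ for the result of replacing $\tau_s$ by $\tau_s^\pm$.

\begin{lemma}\label{lem:step}
Let $L<t\leq N$, let $\omega$ be a roster at time $t-1$, and let $T\in\T$. Suppose that $S\subseteq I$ is a set of $a$ indices whose types are compatible with $T$. Then
\begin{align*}
f_{t-1}(\omega)\leq{}&(\ell-1)f_t(\omega+T)+\sum_{s\in S}\big(f_t(\omega_s^+)+f_t(\omega_s^-)\big)\\
&+(t+2g-1-\ell-2a)f_t(\omega).
\end{align*}
\end{lemma}
\begin{proof}
We have $D_{t-1}=Y_t\otimes D_t$, and $x_{s,h}$ acts on this tensor product as $\eta_{s,h}\otimes1+1\otimes x_{s,h}$ for $s<t$. Therefore,
\[K_\omega\otimes_{R_{t-1}}D_{t-1}\cong C\otimes_{R_t}D_t,\]
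where $C$ is the following complex of free $R_t$-modules. Its underlying module is $K_\omega\otimes_\Q Y_t$, with $K_\omega$ now formed over $R_t$. Its differential is the sum of two terms. The first is the differential of $K_\omega$, with each $x_{s,h}$ replaced by $x_{s,h}+\eta_{s,h}$. The second is $\sum_h\pm x_{t,h}\partial_h$.

Let $h^1,\ldots,h^{2g}$ be an ordering of $\B$ as in Definition \ref{def:compatible}. Assign weights to the basis of $Y_t$ as follows.
\begin{itemize}
\item The vectors $1_t,h^1_t,\ldots,h^\ell_t$ have weight $\ell$.
\item For $i>\ell$, the vector $h^i_t$ has weight $i$.
\item If $s\in S$ and the active color of $\tau_s$ is $h^i$, then $G_{s,t}$ has weight $i$.
\item All other vectors $G_{s,t}$ have weight $0$.
\end{itemize}
The operator $\partial_h$ preserves weight if $h\in T$, and it raises weight otherwise. The operator $\eta_{s,h}$ occurs in the differential only if $s\in I$ and $h$ is a color of $\tau_s$. By compatibility, such an operator preserves weight if $s\in S$ and $h$ is the active color of $\tau_s$, and it raises weight otherwise.

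Thus, no component of the differential lowers weight, and
\[P(C\otimes_{R_t}D_t)\leq P(\mathrm{gr}\,C\otimes_{R_t}D_t).\]
The complex $\mathrm{gr}\,C$ is the direct sum of the following pieces.
\begin{enumerate}
\item The vectors of weight $\ell$ give $K_\omega\otimes K_t(T,\mathbf1)=K_{\omega+T}$, after changing the signs of some basis vectors.
\item For $s\in S$ with active color $h$, the vectors $G_{s,t}$ and $h_t$ span a weight space. On it, the only change to the differential of $K_\omega$ is the substitution of $x_{s,h}+\eta_{s,h}$ for $x_{s,h}$. This variable occurs only in the factor $K_s(\tau_s)$. By Lemma \ref{lem:split}, we obtain the sum of the two complexes in which this factor is replaced by $K_s(\tau_s^+)$ and by $K_s(\tau_s^-)$.
\item Each remaining basis vector gives a copy of $K_\omega$. There are $(t-1-a)+(2g-\ell-a)$ of these.
\end{enumerate}
Dividing by $(\ell-1)^{|I|}$ completes the proof.
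\end{proof}

The coefficients in Lemma \ref{lem:step} sum to $t+2g-2$, and
\begin{equation}\label{eq:product}
\prod_{t=L+1}^N(t+2g-2)=\chi_{L+1}(n).
\end{equation}
This reflects the fact that the decomposition preserves Euler characteristics, and it allows us to read the lemma as one step of a Markov chain.

\subsection{Proof of Theorem \ref{thm:estimate}}
We construct a random roster $\omega_t$ at each time $L\leq t\leq N$, and we write $q_t$ for the queue formed by its types. To begin, choose a queue $q_L$ of size at most $L$ with probability $\pi(q_L)/Z_L$, and assign its elements to the indices $1,\ldots,|q_L|$ in any manner.

Given $\omega_{t-1}$, draw a pair $(T,A)$ from the schedule. For each station in $A$ that meets $q_{t-1}$, choose uniformly at random one index of $\omega_{t-1}$ whose type lies in that station. The resulting set $S$ satisfies the hypothesis of Lemma \ref{lem:step}. Since $a\leq2g-\ell$ and $t>4g$, all of the coefficients in that lemma are non-negative. Let $\omega_t$ be one of the rosters on the right side of its inequality, chosen with probability equal to its coefficient divided by $t+2g-2$. Taking expectations in the lemma, we obtain
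\[\mathbb{E}f_{t-1}(\omega_{t-1})\leq(t+2g-2)\,\mathbb{E}f_t(\omega_t).\]
We iterate this inequality and apply \eqref{eq:ends} at both ends. Since $P(D_N)=1$, equation \eqref{eq:product} gives
\begin{equation}\label{eq:moment}
\beta_{L+1}(n;u)\leq P(D_L)\leq\mathbb{E}f_L(\omega_L)\leq\chi_{L+1}(n)\,\mathbb{E}z^{|q_N|}.
\end{equation}

It remains to bound the last expectation. In the step from $t-1$ to $t$, an element of type $\tau$ is added with probability $(\ell-1)\nu(\tau)/(t+2g-2)$. A given element in the station $\sigma$ is selected with probability $\alpha/q_\sigma$, where $q=q_{t-1}$. Once selected, it takes each of its two steps with probability $1/(t+2g-2)$. Thus, the queues $q_t$ form a Markov chain with transition matrices
\[\mathrm{Id}+\frac{\G}{t+2g-2}.\]
These matrices have non-negative entries, since the total rate of leaving a queue is at most $4g$, and they fix $\pi$ by Lemma \ref{lem:invariant}. The law of $q_L$ is bounded pointwise by $\pi/Z_L$, so, by induction, the same is true of the law of every $q_t$. Therefore,
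\[\mathbb{E}z^{|q_N|}\leq\frac1{Z_L}\sum_q\pi(q)z^{|q|}=\frac{(1-z\rho)^{-M}}{Z_L}.\]
Together with \eqref{eq:moment}, this proves the theorem.\qed

\end{document}
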